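\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\def\e{\varepsilon}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\M{{\mathbf M}^{m\times d}}
\def\cE{{\mathcal E}}
\def\cQ{{\mathcal Q}}
\def\cN{{\mathcal N}}

\title{A closure theorem for $p$-Dirichlet energies\\ and the homogenized limits of non-local functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} For every $1<p<\infty$ we characterize, by a contraction inequality, the $\Gamma$-limits of convolution-type $p$-energies on perforated domains and, in dimension at least three, those of weighted $p$-Dirichlet integrals. In the scalar case the homogenized densities are, up to closure, the $p$-th powers of the norms of subspaces of quotients of $L^p$.

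\smallskip
\noindent{\bf Keywords:} homogenization, perforated domains, non-local functionals, closure problem, Lipschitz extension

\smallskip
\noindent{\bf AMS Classifications.} 49J45, 35B27, 74Q05, 31C45, 46B20

\section{Introduction}

Let $1<p<\infty$ and let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set with Lipschitz boundary. The subject of this paper is the family of convolution energies on perforated domains
\begin{equation}\label{conv}
\frac1{\e^{d+p}}\int_{(\Omega\cap\e E)^2}a\Bigl(\frac{y-x}{\e}\Bigr)|u(y)-u(x)|^p\,dx\,dy,
\end{equation}
together with their local counterparts $\int_\Omega b(x)|\nabla u|^p\,dx$. We call a Borel function $a\ge0$ an \emph{admissible kernel} if $\int a(\xi)(1+|\xi|^p)\,d\xi<\infty$ and $a$ is bounded away from zero near the origin.

For a periodic connected open set $E$ with Lipschitz boundary, Braides, Chiad\`o Piat and D'Elia \cite{BCD} constructed extension operators adapted to \eqref{conv}, in the spirit of \cite{ACDP}. Combining these with the theory of \cite{AABPT}, they proved that the energies \eqref{conv} $\Gamma$-converge to $\int_\Omega f_{a,E}(Du)\,dx$, where
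\begin{equation}\label{cell}
f_{a,E}(\Xi)=\inf\Bigl\{\int_{Q\cap E}\int_E a(y-x)|v(y)-v(x)|^p\,dy\,dx:\ v-\Xi x\ \text{periodic}\Bigr\}.
\end{equation}
We study the converse problem. Which densities are given by \eqref{cell}? More generally, which functionals can be reached when the kernel and the perforation vary freely, so that no uniform extension operator is available?

For $p=2$ the answers are classical. Marino and Spagnolo \cite{MS} showed that isotropic Dirichlet integrals generate all uniformly elliptic quadratic integrals. Mosco \cite{Mo} showed that degenerate sequences lead to Dirichlet forms, which the Beurling--Deny formula represents by local integrals and pair interactions. Camar-Eddine and Seppecher \cite{CS} proved that, in dimension three, every Dirichlet form vanishing on constants is such a limit.

For $p\ne2$ the known results are examples and necessary conditions. Non-local limits of $p$-Dirichlet integrals were computed in \cite{BB}. Braides and Dal Maso \cite{BD} showed that the natural analogue of the Beurling--Deny representation fails for limits of non-local $p$-energies. We know of no earlier description of the closure for any $p\in(1,\infty)\setminus\{2\}$, even among homogeneous integral functionals.

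We give such a description. A functional $F$ on $L^p$ is a limit of convolution energies on connected Lipschitz perforated domains if and only if it is lower semicontinuous, $F(0)=0$, and
\begin{equation}\label{C}
\sum_{j=1}^kF\bigl(T_j(u_1,\dots,u_n)\bigr)\le\sum_{i=1}^nF(u_i)
\end{equation}
for all $n,k$ and all $1$-Lipschitz maps $T:\ell_p^n\to\ell_p^k$. If $d\ge3$, the same functionals are the limits of the integrals $\int b(x)|\nabla u|^p\,dx$, and also of convolution energies built on any one prescribed radial kernel. The precise statement, which includes vector-valued functions, is Theorem \ref{main}.

As an application, in Section \ref{sect-hom} we determine the closure of the set of densities \eqref{cell}. Here only linear maps $T$ matter, and the answer is a classical family of Banach spaces. For instance, $(\sum_i|\xi_i|^r)^{p/r}$ is a limit of such densities if and only if $r$ lies between $2$ and $p$.

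Inequality \eqref{C} is not new. For scalar functions and $T(0)=0$ it is a case of the generalized $p$-contraction property, introduced by Kajino and Shimizu \cite{KS} in analysis on fractals, and its stability under limits is known. Our contribution is its sufficiency. We approximate $F$ by finite networks with hidden vertices, and then build those networks inside $\Omega$. The first step rests on the observation that every inequality valid for all networks is induced by a Lipschitz map between $\ell_p$ spaces. The separation argument which produces this map is the one behind Ball's criterion for Lipschitz extension \cite{Ba}. Related dualities appear in Kwapie\'n's factorization theorem \cite{Kw}, in vertex sparsification \cite{MM}, and in the algebraic theory of discrete optimization \cite{CCCJZ}. The idea of realizing a network by thin conductors in three dimensions is taken from the quadratic theory \cite{CS}.

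We impose no bound on the contrast of the coefficients which is uniform along the sequence. We leave open the closure of the \emph{local} integrals in the plane, where conductors cannot cross.

\subsubsection*{Notation}
\begin{itemize}
\item $Q=(0,1)^d$, and periodic means $\Z^d$-periodic. Functions take values in $\R^m$, $m\ge1$, and $L^p=L^p(\Omega;\R^m)$.
\item For $y=(y_1,\dots,y_n)\in(\R^m)^n$ we set $|y|_p^p=\sum_i|y_i|^p$.
\item $\M$ is the space of $m\times d$ matrices, and
$$
|\Xi|_*^p=\int_{S^{d-1}}|\Xi e|^p\,de\ \Big/\int_{S^{d-1}}|e\cdot e_1|^p\,de .
$$
For $m=1$ this is the Euclidean norm. For a unit vector $\nu$ we have $|\Xi|_*\ge|\Xi\nu|$, with equality if $\Xi=z\otimes\nu$. Indeed, $\Xi\nu\otimes\nu$ is the mean of $\Xi$ and $\Xi(2\nu\otimes\nu-I)$, which have the same norm.
\item An integral over $E$ containing $Du$ is $+\infty$ unless $u|_E\in W^{1,p}(E;\R^m)$.
\item $\Gamma$-limits are taken in the strong topology of $L^p$. A $\Gamma$-limit is a \emph{Mosco limit} if the liminf inequality also holds along weakly convergent sequences. On proper convex lower semicontinuous functionals on $L^p$, Mosco convergence is metrizable. In this class, an increasing sequence with proper supremum Mosco converges to that supremum, and a decreasing sequence of non-negative functionals Mosco converges to the lower semicontinuous envelope of its infimum. See \cite[Chapter 3]{At}.
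\end{itemize}

\section{The closure theorem}

We first give a name to property \eqref{C}.

\begin{definition}
A map $T=(T_1,\dots,T_k):(\R^m)^n\to(\R^m)^k$ is a \emph{$p$-contraction} if $|T(y)-T(y')|_p\le|y-y'|_p$ for all $y,y'$.

A functional $F$ with values in $[0,+\infty]$, defined on $L^p$ or on $(\R^m)^V$ with $V$ finite, is \emph{$p$-contractive} if $F(0)=0$ and \eqref{C} holds for all $n,k$, all $p$-contractions $T$ (applied pointwise) and all $u_1,\dots,u_n$.

A continuous $f:\M\to[0,+\infty)$ is \emph{linearly $p$-contractive} if $f(0)=0$ and $f$ satisfies \eqref{C} for all linear $p$-contractions. These act on matrices by $T_j(\Xi_1,\dots,\Xi_n)\gamma=T_j(\Xi_1\gamma,\dots,\Xi_n\gamma)$, $\gamma\in\R^d$.
\end{definition}

\begin{thm}\label{main}
For $F:L^p\to[0,+\infty]$ the following are equivalent.
\begin{itemize}
\item[(a)] $F$ is lower semicontinuous and $p$-contractive.
\item[(b)] $F$ is the $\Gamma$-limit of functionals $\int_{\Omega^2}a_j(x,y)|u(y)-u(x)|^p\,dx\,dy$ with Borel kernels $a_j\ge0$.
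\item[(c)] $F$ is the $\Gamma$-limit of functionals
$$
\int_{E_j\times E_j}a_j(y-x)|u(y)-u(x)|^p\,dx\,dy,
$$
where the $a_j$ are bounded admissible kernels whose supports shrink to the origin, and the $E_j\subset\Omega$ are connected open Lipschitz sets with $|\Omega\setminus E_j|\to0$.
\end{itemize}
If $d\ge3$ and $a$ is any radial admissible kernel, they are also equivalent to each of the following, in which $\lambda_j>0$ and the $E_j$ are as in {\rm(c)}.
\begin{itemize}
\item[(d)] $F$ is the $\Gamma$-limit of functionals $\lambda_j\int_{E_j}|Du|_*^p\,dx$.
\item[(e)] $F$ is the $\Gamma$-limit of functionals $\int_\Omega b_j(x)|Du|_*^p\,dx$, with $b_j>0$ and $b_j,1/b_j\in L^\infty(\Omega)$.
\item[(f)] $F$ is the $\Gamma$-limit, with $\e_j\to0$, of functionals
$$
\frac{\lambda_j}{\e_j^{d+p}}\int_{E_j\times E_j}a\Bigl(\frac{y-x}{\e_j}\Bigr)|u(y)-u(x)|^p\,dx\,dy .
$$
\end{itemize}
In each case the sequence can be chosen to converge in the sense of Mosco.
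\end{thm}

Every sequence of functionals on $L^p$ has a $\Gamma$-convergent subsequence. The theorem therefore describes all the possible asymptotic behaviours of these energies.

\subsection{Technical lemmas and proof of the main result}

The proof has three stages. Lemma \ref{key} solves the problem in finite dimension. Lemma \ref{ideal} approximates $F$ by networks whose vertices are perfectly conducting subsets of $\Omega$. Lemmas \ref{realconv} and \ref{realloc} realize these networks by non-local and by local energies. We begin with three elementary facts.

\begin{lemma}\label{basic}
A lower semicontinuous $p$-contractive functional $F$ is convex, and $F(tu)=|t|^pF(u)$ for $t\ne0$. The same holds for linearly $p$-contractive functions.
\end{lemma}

\begin{proof}
For $N\in\mathbb N$ the maps $y\mapsto N^{-1/p}(y,\dots,y)$ and $(y_1,\dots,y_N)\mapsto N^{1/p-1}\sum_iy_i$ are linear $p$-contractions. They give the two inequalities in $F(N^{1/p}u)=NF(u)$. Hence $F(tu)=t^pF(u)$ when $t>0$ and $t^p$ is rational. Lower semicontinuity gives $F(tu)\le t^pF(u)$ for all $t>0$, and equality follows on replacing $t$ by $1/t$. The map $y\mapsto-y$ shows that $F$ is even. The second map above, with $N=2$, now gives midpoint convexity, and hence convexity.
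\end{proof}

\begin{lemma}\label{chain}
Let $E\subset\Omega$ be open, and let $f$ be a Borel function on $E\times\M$ with $c|\Xi|^p\le f(x,\Xi)\le C|\Xi|^p$, $c>0$. If every $f(x,\cdot)$ is linearly $p$-contractive, then $\int_Ef(x,Du)\,dx$ is lower semicontinuous and $p$-contractive on $L^p$.
\end{lemma}

\begin{proof}
Lower semicontinuity follows from convexity and coerciveness. If $T$ is a smooth $p$-contraction, each $DT(y)$ is a linear $p$-contraction, and \eqref{C} follows from the chain rule. A general $T$ is the uniform limit of its mollifications, which are $p$-contractions. We conclude by lower semicontinuity.
\end{proof}

\begin{lemma}\label{sep}
{\rm(i)} Let $\mathcal C$ be a convex cone of finite, non-negative, convex, $p$-homogeneous functions on a finite-dimensional space, and let $\cE$ be a function of the same kind. Suppose that every inequality
\begin{equation}\label{valid}
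\sum_{j=1}^k\cQ(v_j)\le\sum_{i=1}^n\cQ(u_i)
\end{equation}
which holds for all $\cQ\in\mathcal C$ also holds for $\cE$. Then $\cE$ is a locally uniform limit of elements of $\mathcal C$.

{\rm(ii)} Let $\phi_1,\dots,\phi_N$ be finite convex functions on a finite-dimensional affine space, with $\max_l\phi_l$ coercive. If $\inf\sum_lw_l\phi_l\le0$ for every $w\in[0,\infty)^N$, then there is a point at which all the $\phi_l$ are non-positive.
\end{lemma}

\begin{proof}
(i) Fix points $z_1,\dots,z_N$. Suppose that $(\cE(z_l))_l$ is not in the closure of the cone $\{(\cQ(z_l))_l:\cQ\in\mathcal C\}\subset\R^N$. Then there are $c_l\in\R$ with $\sum c_l\cE(z_l)<0\le\sum c_l\cQ(z_l)$ for all $\cQ$. Take as $u_i$ the origin and the points $c_l^{1/p}z_l$ with $c_l>0$. Take as $v_j$ the points $|c_l|^{1/p}z_l$ with $c_l<0$. Then \eqref{valid} holds on $\mathcal C$ and fails for $\cE$, a contradiction. Hence some sequence in $\mathcal C$ converges to $\cE$ on a countable dense set. By convexity it converges locally uniformly.

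(ii) The set of $t\in\R^N$ such that $t_l\ge\phi_l(z)$ for some $z$ and all $l$ is convex, and it is closed by coerciveness. If it did not contain $0$, there would be $w$ with $w\cdot t\ge1$ on this set. Since the set is stable under increasing the coordinates, $w\ge0$. This contradicts the assumption.
\end{proof}

A \emph{network} with a finite non-empty set of terminals $V$ consists of a finite set $V'\supset V$ and of weights $w_{\alpha\beta}\ge0$ on the unordered pairs of distinct elements of $V'$. Its \emph{trace} is the function
$$
\cQ(u)=\min\Bigl\{\sum_{\{\alpha,\beta\}}w_{\alpha\beta}|\bar u(\alpha)-\bar u(\beta)|^p:\ \bar u:V'\to\R^m,\ \bar u|_V=u\Bigr\}.
$$
Projection onto a ball does not increase the energy, so there is a minimizer with $\max|\bar u|=\max|u|$. Traces are convex and $p$-homogeneous. They form a convex cone, because two networks can be superposed with their hidden vertices kept disjoint.

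The next lemma is the core of the proof.

\begin{lemma}\label{key}
Every continuous $p$-contractive function $\cE:(\R^m)^V\to[0,\infty)$ is a locally uniform limit of traces of networks with strictly positive weights.
\end{lemma}

\begin{proof}
Adding $\delta$ to all weights and letting $\delta\to0$, we see that positivity is no restriction. By Lemmas \ref{basic} and \ref{sep}(i), it suffices to prove the following claim: \emph{if \eqref{valid} holds for all traces, then $v=T(u)$ for a $p$-contraction $T$.} Here $u=(u_1,\dots,u_n)$ maps $V$ into $Y=(\R^m)^n$, and $v=(v_1,\dots,v_k)$ maps $V$ into $Y'=(\R^m)^k$.

Let $H\subset Y$ be a finite set containing $u(V)$. We use its points as hidden vertices: let $V'$ be the disjoint union of $V$ and $H$. Define $\bar u:V'\to Y$ by $\bar u=u$ on $V$ and $\bar u(h)=h$ on $H$. Take any weights $w$ on $V'$, with trace $\cQ$. The components of $\bar u$ are competitors for the $\cQ(u_i)$, so
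$$
\sum_i\cQ(u_i)\le\sum_{\{\alpha,\beta\}}w_{\alpha\beta}|\bar u(\alpha)-\bar u(\beta)|_p^p .
$$
The minimum problems for the $v_j$ are independent of one another, so
$$
\sum_j\cQ(v_j)=\min\Bigl\{\sum_{\{\alpha,\beta\}}w_{\alpha\beta}|\bar v(\alpha)-\bar v(\beta)|_p^p:\ \bar v:V'\to Y',\ \bar v|_V=v\Bigr\}.
$$
By \eqref{valid}, Lemma \ref{sep}(ii) applies to the functions
$$
\phi_{\alpha\beta}(\bar v)=|\bar v(\alpha)-\bar v(\beta)|_p^p-|\bar u(\alpha)-\bar u(\beta)|_p^p
$$
on the affine space of extensions of $v$. Their maximum is coercive because the values on $V$ are fixed. We obtain a single extension $\bar v$ with $|\bar v(\alpha)-\bar v(\beta)|_p\le|\bar u(\alpha)-\bar u(\beta)|_p$ for all $\alpha,\beta\in V'$.

The restriction $T_H$ of $\bar v$ to $H$ is thus $1$-Lipschitz. The pair formed by $\alpha\in V$ and $u(\alpha)\in H$ gives $T_H(u(\alpha))=v(\alpha)$. Now let $H$ increase to a countable dense subset of $Y$. A diagonal subsequence of the $T_H$ converges on this set, and the limit extends by continuity to the required $T$.
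\end{proof}

We now place networks inside $\Omega$. Suppose that the terminals index disjoint non-empty open sets $\Omega_\alpha$, called \emph{cells}, which cover $\Omega$ up to a null set. A system of \emph{nodes} is a family of disjoint sets $N_\alpha\subset\Omega$ of positive measure, indexed by $\alpha\in V'$. Its \emph{defect} is the measure of
$$
Z=\Omega\setminus\bigcup_{\alpha\in V}(N_\alpha\cap\Omega_\alpha).
$$
The associated \emph{ideal energy} is
$$
\cN(u)=\sum_{\{\alpha,\beta\}}w_{\alpha\beta}|\bar u(\alpha)-\bar u(\beta)|^p
$$
if $u$ equals a constant $\bar u(\alpha)$ a.e.\ on each $N_\alpha$, and $\cN(u)=+\infty$ otherwise. It is proper, convex and lower semicontinuous on $L^p$.

\begin{lemma}\label{ideal}
Let $F$ satisfy {\rm(a)}. There are networks with positive weights, cells, and positive numbers $\eta_j\to0$ with the following property. For any choice of nodes for the $j$-th network with defect at most $\eta_j$, the ideal energies $\cN_j$ Mosco converge to $F$.
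\end{lemma}

\begin{proof}
As cells $\Omega_\alpha$, $\alpha\in V_j$, we take the non-empty intersections of $\Omega$ with the open dyadic cubes of side $2^{-j}$. We identify $(\R^m)^{V_j}$ with the corresponding step functions. Let $P_j$ be the operator of averaging on the cells, and set $\eta_j=j^{-1}\min_\alpha|\Omega_\alpha|$.

Choose a countable set $D\subset\{F<\infty\}$ such that $\{(u,F(u)):u\in D\}$ is dense in the graph of $F$ over $\{F<\infty\}$. Then choose $\mu_j\to\infty$ so slowly that $\mu_j\|P_ju-u\|_{L^p}^p\to0$ for every $u\in D$. Define
$$
F^j(u)=\inf_{z\in L^p}\bigl\{F(z)+\mu_j\|u-z\|_{L^p}^p\bigr\}.
$$
This functional is finite and convex. It is $p$-contractive: if $z_i$ is almost optimal for $u_i$, use $T_l(z_1,\dots,z_n)$ as a competitor for $T_l(u_1,\dots,u_n)$. Step functions are stable under pointwise maps. So Lemma \ref{key} and homogeneity provide a network with positive weights whose trace $\cQ_j$ satisfies
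\begin{equation}\label{close}
|\cQ_j(u)-F^j(u)|\le j^{-1}\|u\|_{L^p}^p\qquad\text{for }u\in(\R^m)^{V_j}.
\end{equation}
Fix nodes with $|Z_j|\le\eta_j$.

\emph{Lower bound.} Let $u_j\rightharpoonup u$ with $\cN_j(u_j)$ bounded. Let $\hat u_j$ be the step function which takes on $\Omega_\alpha$ the value of $u_j$ on $N_\alpha$. Since $|N_\alpha\cap\Omega_\alpha|\ge(1-1/j)|\Omega_\alpha|$, the sequence $\hat u_j$ is bounded in $L^p$. It coincides with $u_j$ outside $Z_j$, so $\hat u_j\rightharpoonup u$. By \eqref{close} there are $z_j$ with
$$
\cN_j(u_j)\ge\cQ_j(\hat u_j)\ge F(z_j)+\mu_j\|\hat u_j-z_j\|_{L^p}^p-o(1).
$$
Hence $z_j\rightharpoonup u$. As $F$ is convex and lower semicontinuous, $\liminf\cN_j(u_j)\ge F(u)$.

\emph{Upper bound.} The upper $\Gamma$-limit is lower semicontinuous, so we may assume that $u\in D$. Let $\bar u$ be a minimizer for $\cQ_j(P_ju)$ with $\max|\bar u|=\|P_ju\|_\infty$. Set $u_j=\bar u(\alpha)$ on each $N_\alpha$, and $u_j=P_ju$ elsewhere. Then $u_j=P_ju$ outside $Z_j$, and
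$$
\|u_j-P_ju\|_{L^p}^p\le2^p\eta_j\|P_ju\|_\infty^p\le2^pj^{-1}\|u\|_{L^p}^p .
$$
Thus $u_j\to u$, and $\cN_j(u_j)=\cQ_j(P_ju)\le F(u)+\mu_j\|P_ju-u\|_{L^p}^p+o(1)=F(u)+o(1)$.
\end{proof}

In the next two lemmas we fix a network with positive weights, its cells, and $\eta>0$. In each cell $\Omega_\alpha$ we choose finitely many disjoint closed cubes, called \emph{blocks} and labelled $\alpha$, so that the complement $U$ of all the blocks in $\Omega$ has measure less than $\eta$. The set $U$ is open, non-empty and connected.

We shall also use the following fact. A closed connected set, compact or periodic, has arbitrarily close connected open neighbourhoods with smooth boundary, which are periodic in the second case. To obtain them, take the relevant component of a regular superlevel set of a smooth cut-off function.

\begin{lemma}\label{realconv}
There are nodes with defect less than $\eta$ whose ideal energy lies in the Mosco closure of the functionals
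$$
G_{a,E}(u)=\int_{E\times E}a(y-x)|u(y)-u(x)|^p\,dx\,dy,
$$
where $a$ is a bounded admissible kernel supported in $\{|\xi|\le\eta\}$, and $E\subset\Omega$ is a connected open Lipschitz set with $|\Omega\setminus E|<\eta$.
\end{lemma}

\begin{proof}
Fix $o\in U$, and join the centre of each block to $o$ by a polygonal path in $\Omega$ which avoids the other blocks. Choose $\rho<\eta/2$ so that $3\rho$ is smaller than the distance from $o$ to $\partial U$, and than the distance from each path, and from each block, to the other blocks.

For every $\alpha\in V'$ choose a point $o_\alpha$, labelled $\alpha$, with $|o_\alpha-o|<\rho/2$. Along the path of each block labelled $\alpha$, choose a chain of points labelled $\alpha$ which starts in the interior of the block, ends at $o_\alpha$, and has steps shorter than $\rho$. We call \emph{links} the steps of these chains and the pairs $\{o_\alpha,o_\beta\}$, and we orient each link arbitrarily. After a small perturbation, we may assume that the differences $x'-x$, over all ordered pairs of different chosen points, are non-zero and distinct. Each point is at distance greater than $2\rho$ from the blocks with another label.

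Let $K$ be an open cube centred at $0$, of diameter less than $\rho/4$. We take it so small that:
\begin{itemize}
\item the set $2K$ and the sets $x'-x+2K$ are pairwise disjoint;
\item the cubes $x+K$ around the chosen points lie compactly in $\Omega$;
\item the first cube of each chain lies in its block.
\end{itemize}
Let $N_\alpha$ be the union of the open blocks and of the cubes $x+K$ labelled $\alpha$, and let $E_0=\bigcup_\alpha N_\alpha$. These nodes are disjoint, and their defect is less than $\eta$. For $M>0$ set
$$
a_M=M\chi_{2K}+\sum_{\text{links }(x,x')}\omega_{xx'}\,\chi_{x'-x+2K},
$$
where $\omega_{xx'}=M$ for the steps of the chains and $\omega_{o_\alpha o_\beta}=w_{\alpha\beta}|K|^{-2}$.

This kernel is supported in $\{|\xi|\le3\rho/2\}$, so a block does not interact with any node of another label. Two different cubes $x+K$ and $x'+K$ interact only if $x$ and $x'$ are linked, and then the kernel equals the constant $\omega_{xx'}$ on their product. Therefore the terms containing $M$ in $G_{a_M,E_0}(u)$ vanish if and only if $u$ is constant on every node. In that case $G_{a_M,E_0}(u)=\cN(u)$. Thus $G_{a_M,E_0}$ increases to $\cN$ as $M\to\infty$, and so it Mosco converges to $\cN$.

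It remains to connect $E_0$. Add finitely many segments to $\overline{E_0}$ to get a compact connected subset of $\Omega$. Let $E^\delta$ be smooth connected neighbourhoods decreasing to this set, so that $|E^\delta\setminus E_0|\to0$. Since $a_M$ is bounded, $G_{a_M,E^\delta}$ decreases pointwise on $L^p$ to the continuous functional $G_{a_M,E_0}$. This gives Mosco convergence for fixed $M$, and concludes the proof.
\end{proof}

\begin{lemma}\label{realloc}
Let $d\ge3$. There are nodes with defect less than $\eta$, and connected open Lipschitz sets $E_r\subset\!\subset\Omega$ containing them, such that $r^{1-d}\int_{E_r}|Du|_*^p\,dx$ Mosco converges to the ideal energy as $r\to0$.
\end{lemma}

\begin{proof}
Choose in $U$ disjoint closed cubes $K_{\alpha\beta}$ of side $4\ell$, one for each pair of vertices. In coordinates $(t,x')\in\R\times\R^{d-1}$ centred in $K_{\alpha\beta}$, label the slab $K_{\alpha\beta}\cap\{t<-\ell\}$ with $\alpha$ and the slab $K_{\alpha\beta}\cap\{t>\ell\}$ with $\beta$.

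For each label, join all its blocks and slabs by smooth arcs lying in $U\setminus\bigcup K_{\alpha\beta}$. We take the arcs straight near their ends, where they meet a face of a block, or the face $\{|t|=2\ell\}$ of a slab, orthogonally. Since $d\ge3$, they can be taken simple and pairwise disjoint. Thickening them slightly, we obtain connected open Lipschitz nodes $N_\alpha$ with disjoint closures and defect less than $\eta$.

Let $\theta=\theta_{\alpha\beta}>0$ be defined by $\omega_{d-1}\theta^{d-1}(2\ell)^{1-p}=w_{\alpha\beta}$, where $\omega_{d-1}$ is the volume of the unit ball of $\R^{d-1}$. For small $r$, let $E_r$ be the union of the nodes and of the necks
$$
C^r_{\alpha\beta}=\{|t|\le\ell,\ |x'|<\theta r\}\subset K_{\alpha\beta}.
$$
This set is open, connected and Lipschitz.

If $\cN(u)<\infty$, we modify $u$ in each neck by affine interpolation in $t$. The resulting functions converge to $u$ in $L^p$ and have energy exactly $\cN(u)$.

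For the lower bound, let $u_r\rightharpoonup u$ with $\int_{E_r}|Du_r|_*^p\,dx\le Cr^{d-1}$. By the Poincar\'e inequality, $u_r$ converges in $W^{1,p}(N_\alpha)$ to a constant $\bar u(\alpha)$. Let $m_r^\pm$ be the means of $u_r$ on the two bases $\{t=\pm\ell\}$ of a neck. Jensen's inequality gives
$$
r^{1-d}\int_{C^r_{\alpha\beta}}|Du_r|_*^p\,dx\ge r^{1-d}\int_{C^r_{\alpha\beta}}|\partial_tu_r|^p\,dx\ge w_{\alpha\beta}|m_r^+-m_r^-|^p .
$$
By symmetry, it remains to show that $m_r^+\to\bar u(\beta)$.

For $0\le s\le\ell/2$ let $m_r(s)$ be the mean of $u_r$ on the disc $\{t=\ell+s,\ |x'|<\theta r+s\}$. Then $|m_r'(s)|$ is bounded by a constant times the mean of $|Du_r|$ on that disc. H\"older's inequality and the energy bound yield
$$
|m_r(0)-m_r(\ell/2)|\le C\Bigl(\int_0^{\ell/2}\Bigl(\frac r{\theta r+s}\Bigr)^{\frac{d-1}{p-1}}ds\Bigr)^{\frac{p-1}p},
$$
which tends to $0$ by dominated convergence. Finally $m_r(0)=m_r^+$, while $m_r(\ell/2)\to\bar u(\beta)$ by the continuity of traces.
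\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
The double integrals in (b), (c) and (f) are $p$-contractive, as one sees by integrating the inequality that defines a $p$-contraction. In the same way $|\Xi|_*^p$ is linearly $p$-contractive, so Lemma \ref{chain} covers the integrals in (d) and (e).

This property passes to $\Gamma$-limits. Indeed, let $F$ be the $\Gamma$-limit of $p$-contractive functionals $F_j$, and let $u_i^j$ be recovery sequences for $u_i$. Then $T_l(u^j_1,\dots,u^j_n)\to T_l(u_1,\dots,u_n)$ in $L^p$, and
$$
\sum_lF(T_l(u_1,\dots,u_n))\le\liminf_j\sum_lF_j(T_l(u^j_1,\dots,u^j_n))\le\sum_iF(u_i).
$$
Moreover $F(0)=0$, and $\Gamma$-limits are lower semicontinuous. Hence each of (b)--(f) implies (a).

Assume (a). Lemmas \ref{ideal} and \ref{realconv}, with $\eta=\eta_j$, and the metrizability of Mosco convergence give (c), hence (b). If $d\ge3$, Lemmas \ref{ideal} and \ref{realloc} give (d) in the same way. To obtain (e) and (f), it is enough to approximate $I_E(u)=\int_E|Du|_*^p\,dx$ for a fixed Lipschitz set $E\subset\!\subset\Omega$. If $I_E(u)<\infty$, we denote by $\tilde u\in W^{1,p}(\R^d;\R^m)$ an extension of $u|_E$.

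As $\delta\to0$, the functionals $\int_\Omega(\chi_E+\delta)|Du|_*^p\,dx$ decrease to the restriction of $I_E$ to $W^{1,p}(\Omega;\R^m)$. The lower semicontinuous envelope of this restriction is $I_E$, because $u$ can be approximated in $L^p$ by functions $\tilde u+\varphi$ with $\varphi\in C_c^\infty(\Omega\setminus\overline E;\R^m)$. This proves (e).

For (f) we recall the argument of \cite{BBM}. Let $a_\e=\e^{-d-p}a(\cdot/\e)$ and $\kappa=\int a(\xi)|\xi_1|^p\,d\xi$. Since $a$ is radial, $\int a(\xi)|\Xi\xi|^p\,d\xi=\kappa|\Xi|_*^p$. If $I_E(u)<\infty$, dominated convergence gives
$$
G_{a_\e,E}(u)\le\int a(\xi)\int_E\Bigl|\frac{\tilde u(x+\e\xi)-\tilde u(x)}\e\Bigr|^pdx\,d\xi\longrightarrow\kappa I_E(u).
$$
If $u_\e\rightharpoonup u$, then for each $\xi$ the quotients $(u_\e(\cdot+\e\xi)-u_\e)/\e$ converge to $Du\,\xi$ in the sense of distributions on every $E'\subset\!\subset E$. Fatou's lemma in $\xi$, and then $E'\uparrow E$, give $\liminf G_{a_\e,E}(u_\e)\ge\kappa I_E(u)$. Thus $\kappa^{-1}G_{a_\e,E}$ Mosco converges to $I_E$, and (f) follows.
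\end{proof}

\subsection{Comparison with the quadratic case}

Let $p=2$ and $m=1$. If $F$ satisfies (a), the isometric involution $(y_1,y_2)\mapsto(y_1+y_2,y_1-y_2)/\sqrt2$ yields the parallelogram identity. So $F$ is a closed Markovian quadratic form which vanishes on constants. Conversely, for such a form, the restriction of $F^j$ to step functions is a Markovian quadratic form vanishing on constants. It is therefore the energy of a network without hidden vertices, and the proof of Lemma \ref{ideal} applies. We thus recover the closure theorem of \cite{CS}.

The proof of Lemma \ref{key} also shows why $p=2$ is special. Networks without hidden vertices give a contraction defined on the finite set $u(V)$ only. For $p=2$ it extends to the whole space by Kirszbraun's theorem, so pair interactions suffice. For $p\ne2$ Kirszbraun's theorem fails, and the hidden vertices are what provides the extension.

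\begin{example}
For $p\ne2$, the linear inequalities and the Markov property do not imply \eqref{C}. Let $m=1$ and $F(u)=(\int_\Omega|\nabla u|^2dx)^{p/2}$. This functional is lower semicontinuous and decreases under $1$-Lipschitz maps of $\R$. It satisfies \eqref{C} for linear $T$, because Hilbert spaces embed isometrically in $L^p$ by means of Gaussian variables.

Now take non-zero functions $u_1,u_2\ge0$ in $C_c^\infty(\Omega)$ with disjoint supports. If $p>2$, \eqref{C} fails for $T(y_1,y_2)=\max\{y_1,y_2\}$ applied to $(u_1,u_2)$. If $p<2$, it fails for $T(y)=(y^+,y^-)$ applied to $u_1-u_2$. Hence $F$ is not a limit of any of the energies in Theorem \ref{main}.
\end{example}

\section{An application to homogenization}\label{sect-hom}

We return to the periodic problem of \cite{BCD}, and characterize the densities \eqref{cell} in every dimension $d\ge2$.

\begin{thm}\label{hom}
For $f:\M\to[0,\infty)$ the following are equivalent.
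\begin{itemize}
\item[(i)] $f$ is a locally uniform limit of densities $f_{a,E}$, where $a$ is an admissible kernel and $E$ is a periodic connected open set with Lipschitz boundary.
\item[(ii)] $f$ is linearly $p$-contractive.
\item[(iii)] $f$ is a locally uniform limit of functions
\begin{equation}\label{SQ}
\Xi\mapsto\min_{B\in{\mathbf M}^{m\times q}}\ \sum_{l=1}^N|\Xi\gamma_l+B\zeta_l|^p,\qquad q,N\in\mathbb N,\ \gamma_l\in\R^d,\ \zeta_l\in\R^q .
\end{equation}
\end{itemize}
\end{thm}

\begin{proof}
Let $T$ be a linear $p$-contraction. If $v_i$ is a competitor in \eqref{cell} for $\Xi_i$, then $T_j(v_1,\dots,v_n)$ is a competitor for $T_j(\Xi_1,\dots,\Xi_n)$. Hence $f_{a,E}$, which is finite and convex, is linearly p-contractive. The same argument applies to \eqref{SQ}. So each of (i) and (iii) implies (ii).

Assume (ii). Consider the functions
\begin{equation}\label{gain}
g(\Xi)=\min_{\varphi:H\to\R^m}\ \sum_{e=(h,h',\gamma)}w_e\,|\Xi\gamma+\varphi(h')-\varphi(h)|^p,
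\end{equation}
where $H$ is a finite set, the sum runs over finitely many \emph{edges} $e\in H\times H\times\R^d$, and $w_e\ge0$. They are of the form \eqref{SQ}. Taking disjoint unions, we see that they form a convex cone $\mathcal G$.

\smallskip
\emph{Step 1: $f$ is a locally uniform limit of elements of $\mathcal G$.} We use Lemma \ref{sep}(i). Suppose that
$$
\sum_{j=1}^kg(\Theta_j)\le\sum_{i=1}^ng(\Xi_i)\qquad\text{for all }g\in\mathcal G .
$$
Regard $\Xi=(\Xi_i)$ and $\Theta=(\Theta_j)$ as linear maps from $\R^d$ into $Y=(\R^m)^n$ and $Y'=(\R^m)^k$. Take finite sets $H\subset Y$ and $S\subset\R^d$, both containing the origin, and arbitrary weights on the edge set $H\times H\times S$. Using $\varphi(h)=h_i$ as a competitor for $g(\Xi_i)$, we get
$$
\min_{T:H\to Y',\ T(0)=0}\ \sum_ew_e|\Theta\gamma+T(h')-T(h)|_p^p=\sum_jg(\Theta_j)\le\sum_ew_e|\Xi\gamma+h'-h|_p^p .
$$
The edges with $\gamma=0$ provide the coerciveness required in Lemma \ref{sep}(ii). That lemma gives one map $T$ such that
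\begin{equation}\label{equiv}
|\Theta\gamma+T(h')-T(h)|_p\le|\Xi\gamma+h'-h|_p
\end{equation}
on every edge. Let $H$ and $S$ increase to dense sets. A diagonal argument gives $T:Y\to Y'$ satisfying \eqref{equiv} for all $h,h'\in Y$ and $\gamma\in\R^d$.

The choice $\gamma=0$ shows that $T$ is a $p$-contraction. The choice $h=h'+\Xi\gamma$ gives $T(h'+\Xi\gamma)=T(h')+\Theta\gamma$. By Rademacher's theorem $T$ is differentiable at some point. Its differential $A$ there is a linear $p$-contraction with $A\Xi=\Theta$. By (ii), $\sum_jf(\Theta_j)\le\sum_if(\Xi_i)$. This completes Step 1, and proves (iii).

\smallskip
\emph{Step 2: every $g\in\mathcal G$ satisfies {\rm(i)}.} The function $g^{1/p}$ is the distance of $(\Xi\gamma_e)_e$ from a fixed subspace, in a fixed seminorm. It is therefore continuous in the vectors $\gamma_e$, and we may assume that these are rational. Multiplying them by a common denominator $D$, and the weights by $D^{-p}$, we may assume that $\gamma_e\in\Z^d$. An edge $(h,h,\gamma)$ of weight $w$ can be replaced by the edges $(h,h^*,\gamma)$ and $(h^*,h,0)$ of weight $2^{p-1}w$, where $h^*$ is a new vertex. So we may also assume that $h\ne h'$ on every edge.

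Choose points $x_h\in Q$ such that the differences $x_{h'}-x_h$, $h\ne h'$, are non-zero and distinct modulo $\Z^d$. Let $K$ be an open cube centred at $0$, so small that $x_h+K\subset Q$ for all $h$, and that the translates of $2K$ by different vectors of the form $x_{h'}+\gamma-x_h$ (with $h,h'\in H$, $\gamma\in\Z^d$) are disjoint. Set
$$
E_0=\bigcup_{h\in H}(x_h+K+\Z^d),\qquad a=\chi_{2K}+|K|^{-2}\sum_{e=(h,h',\gamma)}w_e\,\chi_{x_{h'}+\gamma-x_h+2K}.
$$
The kernel $a$ is admissible, bounded and compactly supported. On $E_0$, its first term couples each cube only with itself. The term of the edge $(h,h',\gamma)$ couples only $x_h+K$ with $x_{h'}+\gamma+K$, and the integer translates of this pair.

Given a competitor $v$ in \eqref{cell}, let $\varphi(h)$ be its mean on $x_h+K$. Its mean on $x_{h'}+\gamma+K$ is then $\varphi(h')+\Xi\gamma$. Jensen's inequality shows that $f_{a,E}\ge g$ for every periodic $E\supset E_0$.

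Add to $\overline{E_0}$ a locally finite periodic family of segments which makes it connected. Let $E^\delta$ be smooth connected periodic neighbourhoods of the resulting set, with $|Q\cap E^\delta\setminus E_0|\to0$. Let $\varphi$ be optimal in \eqref{gain}. Define $v=\varphi(h)+\Xi\gamma$ on $x_h+\gamma+K$, and $v=\Xi x$ outside $E_0$. Then $v-\Xi x$ is bounded and periodic, and the pairs in $E_0\times E_0$ contribute exactly $g(\Xi)$ to \eqref{cell}. Hence
$$
g(\Xi)\le f_{a,E^\delta}(\Xi)\le g(\Xi)+C\,|Q\cap E^\delta\setminus E_0|,
$$
with $C$ independent of $\delta$. So $f_{a,E^\delta}\to g$ pointwise, and by convexity locally uniformly.
\end{proof}

Kwapie\'n's theorem \cite{Kw} states that a Banach space $X$ is isometric to a subspace of a quotient of an $L^p$ space if and only if $\|\cdot\|_X^p$ satisfies \eqref{C} for all linear contractions $\ell_p^n\to\ell_p^k$. For $m=1$, the equivalence of (ii) and (iii) is a finite-dimensional form of it. We obtain the following counterpart, for every $p$, of the theorem of Marino and Spagnolo.

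\begin{corollary}
Let $f:\M\to[0,\infty)$ be continuous, with $c|\Xi|^p\le f(\Xi)\le C|\Xi|^p$, $c>0$. Then $\int_\Omega f(Du)\,dx$ satisfies the conditions of Theorem {\rm\ref{main}} if and only if $f$ satisfies those of Theorem {\rm\ref{hom}}.

In particular, for $m=1$ and $d\ge3$, this functional is a $\Gamma$-limit of isotropic integrals $\int_\Omega b_j(x)|\nabla u|^p\,dx$ if and only if $f^{1/p}$ is a norm for which $\R^d$ is isometric to a subspace of a quotient of an $L^p$ space.
\end{corollary}

\begin{proof}
If the integral is $p$-contractive, \eqref{C} for linear $T$ and linear $u_i$ gives (ii). The converse is Lemma \ref{chain}.
\end{proof}

\begin{rmk}
Let $m=1$ and $f_r(\xi)=\|\xi\|_{\ell_r^d}^p$, with $1\le r\le\infty$. Then $f_r$ satisfies the conditions of Theorem \ref{hom} if and only if
$$
\min\{2,p\}\le r\le\max\{2,p\}.
$$
By transposition, (ii) is unchanged when $p$ and $r$ are replaced by their conjugate exponents. So we may assume that $p\le2$.

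The case $r=p$ is immediate. If $p<r\le2$, then $f_r(\xi)=c\,\mathbb E|\sum_i\xi_iX_i|^p$ with independent symmetric $r$-stable variables $X_i$, and (ii) follows by integration.

If $r<p$, then (ii) fails for the $p$-contraction $2^{-1/p}(y_1+y_2,y_1-y_2)$ applied to $(e_1,e_2)$.

Finally, the $2$-uniform convexity of $\ell_p$ \cite{BCL} says that $f=\|\cdot\|_{\ell_p}^p$ satisfies
$$
\Bigl(\frac{f(\xi+\zeta)+f(\xi-\zeta)}2\Bigr)^{2/p}\ge f(\xi)^{2/p}+(p-1)f(\zeta)^{2/p}.
$$
This inequality passes to the functions \eqref{SQ}: choose minimizers for $\xi\pm\zeta$, and use their half-sum and half-difference for $\xi$ and $\zeta$. It then passes to their limits. For $r>2$ it fails for $f_r$, with $\xi=e_1$, $\zeta=te_2$ and $t$ small.
\end{rmk}

\begin{rmk}
Perforations produce densities which no kernel can produce on a solid domain. For $E=\R^d$ and $m=1$, the densities \eqref{cell} and their limits have the form $f(\xi)=\int_{S^{d-1}}|\xi\cdot z|^p\,d\nu(z)$ with $\nu\ge0$. Suppose that $f_r$ has this form, with $2<r<p$. The second derivative of $t\mapsto f_r(e_1+te_2)$ vanishes at $t=0$, so $z_1z_2=0$ for $\nu$-a.e.\ $z$. This forces $f_r(e_1+te_2)=1+|t|^p$, which is false. By the previous remark, $f_r$ is nevertheless a limit of homogenized densities of periodic connected perforated domains.
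\end{rmk}

\end{document}
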